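\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\SU{\operatorname{SU}}
\def\Spin{\operatorname{Spin}}
\def\Hol{\operatorname{Hol}}
\def\ddb{i\partial\bar\partial}

\title{Complete $\Spin(7)$ and $G_2$-manifolds with quadratic curvature decay and infinite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct complete simply connected manifolds with holonomy $\Spin(7)$, and with holonomy $G_2$, whose curvature decays quadratically and whose second Betti number is infinite. Their volume growth can have any real rate in an interval below $6$. Their tangent cones at infinity are not unique and are not all metric cones. Thus quadratic curvature decay does not force an end with exceptional holonomy to be asymptotically conical or asymptotically torus-fibred conical.

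The manifolds are toric. They are Seifert torus bundles over Calabi Yau orbifolds obtained by gluing infinitely many quotients of a single conically singular space.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Cav}, Cavalleri builds complete $\Spin(7)$-metrics on $T^2$-bundles over asymptotically conical (AC) Calabi Yau 3-folds, following the construction of $G_2$-metrics on circle bundles by Foscolo, Haskins and Nordstr\"om \cite{FHN}. He calls the resulting ends asymptotically $T^k$-fibred conical ($AT^kC$). These ends are the analogues of the ALE, ALF, ALG and ALH ends of hyperk\"ahler 4-manifolds, and their curvature decays quadratically.

In dimension four such models, together with ALG$^*$ and ALH$^*$, form a complete list. This is due to Chen and Chen \cite{CC} for faster than quadratic decay and to Sun and Zhang \cite{SZ} in general; see \cite{GI} for recent work without the hyperk\"ahler hypothesis. Sun and Zhang propose the study of special holonomy in higher dimensions under suitable curvature assumptions. The basic question is whether quadratic curvature decay again forces a model end.

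In this paper we show that it does not. It does not even force finite topological type.

\begin{theorem}\label{thm:main}
There is $s_0<6$ such that for every $s\in(s_0,6)$ there exists a complete simply connected 8-manifold $(M,g)$ with $\Hol(M,g)=\Spin(7)$ and the following properties, for some $p\in M$ and $C>0$.
\begin{enumerate}
\item $|\mathrm{Rm}|(x)\le C(1+d(p,x))^{-2}$ for all $x\in M$.
\item $b_2(M)=\infty$.
\item $C^{-1}R^s\le\operatorname{Vol}B(p,R)\le CR^s$ for all $R\ge1$.
\item The tangent cone at infinity is not unique, and some tangent cone at infinity is not a metric cone.
\item $M$ is toric in the sense of Madsen and Swann \cite{MS}.
\end{enumerate}
The same holds for 7-manifolds with holonomy $G_2$. In both cases there are also examples in which 3 is replaced by $\operatorname{Vol}B(p,R)=R^{6-o(1)}$.
\end{theorem}

Sha and Shen \cite{SS} proved that non-negative Ricci curvature and a quadratically decaying lower bound on the sectional curvature imply finite topological type when the volume growth is Euclidean. They asked whether the volume hypothesis is needed. Jiang and Yang \cite{JY} showed that it is, with examples of positive Ricci curvature. By theorem \ref{thm:main} it is still needed for metrics with exceptional holonomy and a two-sided curvature bound.

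Ricci-flat manifolds of infinite topological type go back to Anderson, Kronheimer and LeBrun \cite{AKL}. Hattori \cite{Ha1,Ha2} found among them examples with non-integer volume growth and with non-unique tangent cones. The curvature of these hyperk\"ahler metrics does not decay quadratically. We know of no earlier examples with exceptional holonomy that satisfy both 1 and 2.

The idea of the proof is the following. There is a Calabi Yau 3-fold $X$ with one conical singularity, modelled on a cone $C$, which is asymptotic at infinity to a finite quotient of the same cone. We can glue the end of $X$ into the singularity of a much larger copy of a finite quotient of $X$, and repeat this forever. The result is a Calabi Yau orbifold $B$ with quadratic curvature decay and with larger and larger isotropy groups. We remove its singularities by passing to a Seifert torus bundle $M\to B$. Such bundles were first used to obtain smooth manifolds with exceptional holonomy by Foscolo \cite{Fos}, and the $T^2$ version appears in \cite{Cav}.

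Two things have to be arranged. First, $M$ must be smooth and must satisfy the condition $c_1(M)\smile[\omega]=0$ of \cite{FHN,Cav}. This is an infinite system of equations coupling the integral class $c_1(M)$ to the ratios of the gluing scales, and it reduces to a recurrence that we can solve. Secondly, the analysis of \cite{FHN,Cav} needs an AC base, and we replace it by estimates that are uniform over infinitely many scales. The space $X$ comes from theorems of Collins, Guo and Tong \cite{CGT} and of J.~Zhang \cite{Zh}, which are recalled in section \ref{sec:block}.

\paragraph{Organization} Section \ref{sec:prelim} fixes notation. Section \ref{sec:toric} describes the toric orbifolds and the bundle. Section \ref{sec:block} constructs $X$ and develops its linear theory, and section \ref{sec:base} constructs $B$. In section \ref{sec:closed} we find a closed $\Spin(7)$ form, whose properties are proved in section \ref{sec:properties}. Section \ref{sec:G2} treats the $G_2$ case.

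\section{Preliminaries}\label{sec:prelim}

\subsection{$\Spin(7)$ structures}

An $\SU(3)$-structure $(\omega,\Omega)$ on $\R^6$, normalized by
\begin{equation}\label{eq:MA}
\tfrac16\omega^3=\tfrac14\Re\Omega\wedge\Im\Omega,
\end{equation}
determines the $\Spin(7)$ form
\begin{equation}\label{eq:Phi0}
\Phi_0=e^{78}\wedge\omega+e^7\wedge\Re\Omega-e^8\wedge\Im\Omega+\tfrac12\omega^2
\end{equation}
on $\R^6\oplus\R^2$. A $\Spin(7)$-structure is torsion free if and only if its 4-form is closed.

Let $\pi_\pm$ be the projections onto the self-dual and anti-self-dual 4-forms. The space $\Lambda^4_-$ is tangent to the $\mathrm{GL}_8$-orbit of $\Phi_0$ \cite[Chapter 10]{Joy}. Hence there is a smooth equivariant map $Q$ from a neighbourhood of $0\in\Lambda^4_-$ to $\Lambda^4_+$, vanishing to second order, such that $\Phi_0+\chi$ is a $\Spin(7)$ form whenever
\begin{equation}\label{eq:Q}
\pi_+\chi=Q(\pi_-\chi).
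\end{equation}
We identify $\Lambda^4_+$ with $\Lambda^2\R^6\oplus\Lambda^3\R^6$ in such a way that
\begin{equation}\label{eq:plus}
\pi_+\left(e^{78}\wedge\chi_2+e^7\wedge\chi_3+e^8\wedge\chi_3'+\chi_4\right)=(\chi_2+{\star}\chi_4,\ \chi_3+{\star}\chi_3'),
\end{equation}
where $\star$ is the Hodge star of $\R^6$.

\subsection{Toric Calabi Yau 3-folds}

A subdivision of a convex lattice polygon, placed at height one in a lattice of rank three, defines a toric variety with a holomorphic volume form $\Omega$. We write $T^3$ for the compact torus and $T\subset T^3$ for the 2-torus preserving $\Omega$. Each vertex $v$ gives a divisor $D_v$, which is compact when $v$ is interior.

For a triangulation that is projective over the affine cone we use the following standard facts \cite{CLS,HS}. The variety is an orbifold and has no rational cohomology in odd degrees. The $D_v$ generate $H^2$, with relations
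\begin{equation}\label{eq:relations}
\textstyle\sum D_v=0,\qquad\sum v\,D_v=0,
\end{equation}
and the compact $D_v$ generate $H_4$.

\subsection{Weighted spaces}

All our spaces have a radius function $r>0$ and bounded local geometry at scale $r$. We denote by $C^l_\mu$ the weighted H\"older space $C^{l,1/2}_\mu$ of tensors of size $O(r^\mu)$. When there are two conical ends, the same weight is used at both. A \emph{rate} always refers to the pointwise norm.

We use the Fredholm theory of \cite{LM,Mar}. On a 6-manifold with conical ends, a Laplacian $\Delta:C^{l+2}_\mu\to C^l_{\mu-2}$ is Fredholm unless $\mu$ is the rate of a homogeneous solution on one of the cones. Its range is then the $L^2$-annihilator of its kernel at weight $-4-\mu$. On sections invariant under a compact group, only invariant homogeneous solutions matter.

\section{A sequence of toric orbifolds and Seifert bundles}\label{sec:toric}

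We treat two cases together. In both, $k$ is the rank of the torus fibre, $\zeta=e^{2\pi i/m}$ and $N=|\alpha|^2$.
\[
\begin{array}{c|cccccc}
\text{holonomy}&k&m&\alpha&N&\kappa&c\\ \hline
\Spin(7)&2&6&1+\zeta&3&5&1\\
G_2&1&4&2+i&5&7&2
\end{array}
\]

\subsection{The orbifolds}

Let $L=\Z[\zeta]\oplus\Z$. For $n\ge0$ and $j\in\Z/m$ put $v_{n,j}=\alpha^n\zeta^j$. The $v_{n,j}$ are the vertices of a regular polygon $P_n$, which lies in the interior of $P_{n+1}$. Triangulate $P_0$ by the triangles $(0,v_{0,j},v_{0,j+1})$. Triangulate the annulus between $P_n$ and $P_{n+1}$ by
\begin{equation}\label{eq:triangles}
(v_{n,j},v_{n,j+1},v_{n+1,j}),\qquad(v_{n,j},v_{n+1,j-1},v_{n+1,j}).
\end{equation}
Together with $P_n$, the triangles \eqref{eq:triangles} are the lower faces of the convex hull of $P_n\times\{0\}$ and $P_{n+1}\times\{1\}$.

With respect to $L$ we define three toric varieties:
\begin{itemize}
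\item $C_n$, the affine cone given by $P_n$;
\item $X_n$, given by the subdivision of $P_{n+1}$ into $P_n$ and the triangles \eqref{eq:triangles};
\item $B_n$, given by the full triangulation of $P_n$.
\end{itemize}
There are projective contractions $B_{n+1}\to X_n\to C_{n+1}$ and open inclusions $C_n\subset X_n$, $B_n\subset B_{n+1}$. The variety $B_0$ is the canonical bundle of a surface $S$, which is the del Pezzo surface of degree six if $m=6$ and $\mathbb{CP}^1\times\mathbb{CP}^1$ if $m=4$.

Let $L'\subset L$ be generated by the $(v_{0,j},1)$. It has index $1$ if $m=6$ and index $2$ if $m=4$, and it is preserved by multiplication by $\alpha$ on the first factor. Let $C$ and $X$ be defined by the fans of $C_0$ and $X_0$ and the lattice $L'$. Thus $C$ is the anticanonical cone over $S$ if $m=6$, and the conifold if $m=4$.

For $n=0$ the triangles \eqref{eq:triangles} are unimodular in $L'$. Hence $X$ has exactly one singular point $o$, the vertex of $C\subset X$. We write $X^\circ=X\setminus\{o\}$. At infinity $X$ is the quotient of $C$ by a subgroup of $T$ of order $N$ that acts freely away from the vertex.

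Multiplication by $\alpha^n$ gives
\[
C_n=C/\Gamma_n,\qquad X_n=X/\Gamma_n,\qquad\Gamma_n=L/\alpha^nL'\subset T,\qquad|\Gamma_n|=|\Gamma_0|N^n.
\]
In particular, $T$-invariant tensors on $X_n$ are the same as $T$-invariant tensors on the fixed space $X$. We always measure them on $X$, or on $C$, without further comment.

Let $G$ be the group generated by $T^3$ and the rotation by $\zeta$. It acts on all these varieties. It commutes with the \emph{dilations}, the real one-parameter subgroup of the complex torus in the direction $(0,1)\in L$.

\subsection{The bundles}

Consider positive integers $a_n,d_n$ such that
\begin{equation}\label{eq:a}
a_0\equiv1\bmod15,\qquad d_0=1,\qquad d_n\equiv1\bmod30,\qquad a_{n+1}=\kappa a_n-d_n.
\end{equation}
Put $a_{-1}=a_0$ and define $q_n>0$ by
\begin{equation}\label{eq:q}
q_{-1}=1,\qquad\frac{q_n}{q_{n-1}}=\frac{a_n+a_{n-1}}{d_n}.
\end{equation}
Define a function $h$ from the vertices to $\Z^k$ by $h(0)=0$ and
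\[
h(v_{n,j})=a_n\zeta^{n+2j}\in\Z[\zeta]\cong\Z^2\quad(m=6),\qquad h(v_{n,j})=(-1)^ja_n\in\Z\quad(m=4).
\]
Lift the fan of $B_n$ to $L\oplus\Z^k$ by replacing $(v,1)$ with $(v,1,h(v))$. Let $M_n$ be the quotient of the resulting toric variety by $\R_+^k$. Then $M_n\to B_n$ is a principal $T^k$-orbibundle with Chern class $\pm\sum h(v)D_v$. It carries an effective action of $T^{k+3}$. We denote by $T^{k+2}$ the preimage of $T$.

\begin{lemma}\label{lem:smooth}
$M_n$ is a smooth manifold. It is simply connected for $n\ge1$.
\end{lemma}
\begin{proof}
For smoothness we must show, for each triangle $(v,v',v'')$, that the two vectors
\[
(v'-v,h(v')-h(v)),\qquad(v''-v,h(v'')-h(v))
\]
are independent modulo every prime. The determinant of their first components is $\pm1$ for the triangles in $P_0$. For the triangles \eqref{eq:triangles} it is $\pm3^n$ if $m=6$ and $\pm2\cdot5^n$ if $m=4$. So only these primes need to be checked.

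Let $m=6$. By \eqref{eq:a}, $a_n\equiv1\bmod3$. Modulo 3, the values of $h$ on a triangle \eqref{eq:triangles} are therefore $1,\zeta,\zeta^{-1}$ up to a common unit. The differences $\zeta-1=\zeta^2$ and $\zeta^{-1}-1=\zeta^{-2}$ form a basis of $\Z[\zeta]$.

Let $m=4$. By \eqref{eq:a}, $a_n\equiv1\bmod5$ and $a_{n+1}-a_n$ is odd. The side joining two vertices of the same level has first component of norm $2$ modulo $4$, and even second component. The other sides have odd second component. This gives independence modulo 2. Next apply the ring homomorphism $\Z[i]\to\mathbb F_5$ with $i\mapsto2$. After scaling each coordinate by a unit, both triangles \eqref{eq:triangles} become $\{(1,1),(2,-1),(4,1)\}\subset\mathbb F_5^2$. These points are affinely independent.

The group $\pi_1(M_n)$ is the quotient of $L\oplus\Z^k$ by the span of the $(v,1,h(v))$. This span contains $(0,1,0)$ and surjects onto $L$. Since $h(-v)=h(v)$, it contains $2a_0\Z^k$. Rotating the relation $\alpha=1+\zeta$, or $\alpha=2\cdot1+i$, shows that it also contains $(a_1-a_0)\Z^k$. Finally, $a_1-a_0=(\kappa-1)a_0-1$ is coprime to $2a_0$.
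\end{proof}

\section{The building block}\label{sec:block}

\subsection{The cone}

The K\"ahler-Einstein metric of $S$ gives a $G$-invariant Calabi Yau cone metric $\omega_C$ on $C$. Its link $\Sigma$ is smooth, $b_1(\Sigma)=0$, and its Reeb field $\xi$ has direction $(0,1)$.

By \cite{BM}, torus invariant K\"ahler-Einstein metrics on $S$ differ by elements of the complex torus, and invariance under the rotation removes this freedom. Thus $\omega_C$ is the only $G$-invariant Calabi Yau cone metric with this Reeb direction that satisfies \eqref{eq:MA}. Each $C_n$ has such a metric $\omega_{C_n}$, which lifts to a multiple of $\omega_C$.

The circle $T^3/T$ acts on $\Omega$ with weight one, while $\xi$ acts with weight three. Hence $\xi$ acts on $T$-invariant tensors with weights in $3\Z$.

\begin{lemma}\label{lem:cone}
Consider homogeneous $T$-invariant forms on $C$.
\begin{enumerate}
\item There are no harmonic functions with rate in $(-6,-4)\cup(-4,0)\cup(0,2)$. There are no $G$-invariant ones with rate $2$ or $-6$.
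\item There are no harmonic 1-forms with rate in $(-5,1)$.
\item A closed and coclosed 3-form with rate in $(-6,0)$ has rate $-3$ and equals $\sigma+r^{-1}dr\wedge\tau$, with $\sigma,\tau$ harmonic on $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The rates are the solutions of $\mu(\mu+4)=e$, where $e$ is an eigenvalue on $\Sigma$. If an eigenfunction has Reeb weight $w\ne0$, non-negativity of the Kohn Laplacian gives $e\ge|w|(|w|+4)\ge21$. If $w=0$, it is an eigenfunction on $S$, where $\operatorname{Ric}=6g$. By Matsushima's theorem either $e=0$ or $e\ge12$, with equality only for Hamiltonians of Killing fields. A $T$-invariant Killing field on $S$ lies in the Lie algebra of $T$, where the rotation fixes no non-zero vector.

2. We separate variables as in \cite{CT}. Constant functions give the rates $1$ and $-5$. Coclosed eigenforms on $\Sigma$ have eigenvalue at least $8$ and give rates outside $(-5,1)$. An eigenfunction with eigenvalue $\mu(\mu+4)$, $\mu>0$, gives the rates $\mu\pm1$ and $-4-\mu\pm1$. By 1 we have $\mu\ge2$.

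3. In the middle degree the equations are conformally invariant, so we may solve them on the cylinder $\R\times\Sigma$. Besides the forms in the statement, the solutions are $d(r^{\pm\sqrt e}\tau)$, where $\tau$ is a coclosed 2-form on $\Sigma$ with eigenvalue $e>0$. Their rates are $-3\pm\sqrt e$. It is therefore enough to exclude a solution $\gamma$ with rate $\mu\in(-3,0)$.

The components of $\gamma$ in the $\SU(3)$-representations of dimension $1$ and $6$ are harmonic, so they vanish by 1 and 2. Thus $\gamma$ is primitive of type $(2,1)+(1,2)$. Since $\star$ acts on the two types by opposite multiples of $i$, we may assume that $\gamma$ has type $(2,1)$. We may also assume that it has a Reeb weight $3j$.

The vector field $Z=r\partial_r+i\xi$ has type $(0,1)$, and $\mathcal L_Z\gamma=(\mu+3-3j)\gamma$. The constant is non-zero because $0<\mu+3<3$. By Cartan's formula $\gamma=d\beta=\bar\partial\beta$, where $\beta$ is a multiple of $Z\lrcorner\gamma$ and has type $(2,0)$. Then $\bar\partial^*\bar\partial\beta=0$, so $\beta$ is harmonic, with rate $\mu+1\in(-2,1)$. Since $\Omega$ identifies $(2,0)$-forms with $(0,1)$-forms, $\beta=0$ by 2.
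\end{proof}

\begin{lemma}\label{lem:potential}
Let $\beta$ be a closed $G$-invariant real $(1,1)$-form on $\{r<1\}$ or $\{r>1\}$ in $C$. Suppose that $\beta$ is $O(r^\nu)$ with $|\nu|<1$, or $o(1)$, with all weighted derivatives. Then $\beta=\ddb w$ for a $G$-invariant function $w$ that is $O(r^{2+\nu})$, respectively $o(r^2)$, with all weighted derivatives.
\end{lemma}
\begin{proof}
Let $x$ be a $G$-equivariant moment map for $\beta$ and the action of $T^3$. The function $\langle x,(v,1)\rangle$ is constant on $D_v$, and by symmetry the constant does not depend on $v$. We normalize it to be zero. Each $D_v$ meets every level set of $r$, and the $(v,1)$ span $L\otimes\R$. So $x$ satisfies the bound claimed for $w$.

Let $t\in L\otimes\R$ be the logarithmic coordinates of the open orbit modulo $T^3$. The 1-form $\langle x,dt\rangle$ is closed, because $\beta$ has type $(1,1)$. It is smooth across the $D_v$ by our normalization. A constant multiple of its primitive is a potential $w$ for $\beta$.

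Now $r\partial_rw$ is a component of $x$, and the estimate follows by integrating radially. On $\{r<1\}$ we integrate from $r=0$. The limit of $w$ there is a dilation invariant pluriharmonic function, hence a constant, which we subtract.
\end{proof}

\subsection{The metric on $X$}

We use the following two theorems.

\begin{theorem}[{\cite[Theorem 1.1]{CGT}}]\label{thm:CGT}
Let $\hat X$ be an AC K\"ahler manifold with a holomorphic volume form, asymptotic to a Calabi Yau cone. Let $\alpha_0$ be a closed semi-positive $(1,1)$-form whose class has a representative decaying polynomially with all derivatives. Suppose that $\alpha_0+\ddb\psi$ dominates a K\"ahler form, where $\psi$ is smooth outside a compact analytic set $V=\{\psi=-\infty\}$. Then $[\alpha_0]$ contains a unique positive current with locally bounded potentials that is smooth outside $V$, is asymptotic to the cone at a polynomial rate, and solves the Calabi Yau Monge-Amp\`ere equation.
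\end{theorem}

\begin{theorem}[\cite{Zh}]\label{thm:Zhang}
Consider a germ of an isolated log terminal singularity. Suppose that the two cones in its two-step stable degeneration coincide and have smooth link. Then every Ricci-flat K\"ahler metric on the germ with bounded potential is conical. That is, after a diffeomorphism, the metric and the complex structure converge to those of the Calabi Yau cone at a polynomial rate, with all derivatives.
\end{theorem}

Theorem \ref{thm:Zhang} extends work of Hein and Sun \cite{HeS}; see also \cite{CS}. It applies to the vertex of $C$, because the stable degeneration of a Calabi Yau cone is the cone itself \cite{LX}.

\begin{proposition}\label{prop:block}
$X^\circ$ carries a $G$-invariant K\"ahler metric $\omega_X$ satisfying \eqref{eq:MA}. For some $\nu>0$ and in the toric identifications, it differs from the cone metric by $O(r^\nu)$ at $o$ and by $O(r^{-\nu})$ at infinity, with all weighted derivatives.
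\end{proposition}
\begin{proof}
Let $\hat X\to X$ be the toric crepant resolution obtained by adding the centre of $P_0$ if $m=6$, and a diagonal if $m=4$. Let $V$ be its exceptional set. Let $\alpha_0$ be the pullback of a K\"ahler form on $X$ in the $G$-invariant ample class given by the heights $0$ on $P_0$ and $1$ at the vertices of $P_1$.

Every toric divisor class has a representative that is dilation invariant at infinity, and so decays with rate $-2$. For $\psi$ we take a small multiple of $\log|z|^2$, cut off away from $V$, where $z$ are the standard affine coordinates of $C$. Then theorem \ref{thm:CGT} gives a metric $\omega_X$ on $X^\circ$ with bounded potential at $o$ and the required behaviour at infinity. By uniqueness it is $G$-invariant. By theorem \ref{thm:Zhang} it is conical at $o$. It remains to see that this is so in toric coordinates.

Let $p_j\to o$ be a sequence of dilates of the identity of the complex torus. These points are fixed by the rotation. Rescale $\omega_X$ so that $p_j$ is at unit distance from $o$. The rescaled K\"ahler structures converge smoothly to a cone, away from its vertex.

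The Killing field generated by $(v,1)$ vanishes on $D_v$, and its derivative there is the unit rotation of the normal plane. These fields span the Lie algebra of $T^3$. So along a subsequence the $G$-actions converge smoothly. Nearby actions of a compact group are conjugate, so the limit is a toric cone with the same isotropy data as $C$. It is therefore $C$ as a toric variety. Its Reeb field is fixed by the rotation, so its metric is a multiple of $\omega_C$.

The limit of the $p_j$ is fixed by the rotation, and hence lies in the open orbit. A character of the complex torus is determined by being a holomorphic eigenfunction of $T^3$, together with its value at one point of the open orbit. Normalized to be $1$ at $p_j$, the characters therefore converge smoothly. This normalization amounts to a dilation. So rescaled dilates of $\omega_X$ converge in toric coordinates to a multiple of $\omega_C$, and \eqref{eq:MA} fixes the multiple. As the sequence was arbitrary, $\omega_X-\omega_C=o(1)$ at $o$, with all weighted derivatives.

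By lemma \ref{lem:potential}, $\omega_X=\omega_C+\ddb w$ with $w=o(r^2)$. Equation \eqref{eq:MA} says that $w$ solves a linear equation $\Delta_Cw+A\cdot\nabla^2w=0$ with $A=o(1)$. By lemma \ref{lem:cone}.1, for small $\nu$ there is no $G$-invariant homogeneous harmonic function with rate in $[2-\nu,2+\nu]$. On $G$-invariant functions, $\Delta_C$ is then invertible at both weights $2\pm\nu$, with compatible inverses. The same is true after adding a small perturbation. Applying this to a cut-off of $w$ gives $w=O(r^{2+\nu})$.
\end{proof}

On $B_0$ we use Calabi's $G$-invariant AC metric \cite{Cal}. We extend the cone radii to $G$-invariant positive functions $r$ on $X^\circ$ and $B_0$.

We also fix Chern forms for the divisors. On $C\setminus\{o\}$, choose for each $D_v$ an invariant Hermitian metric on $\mathcal O(D_v)$ such that the norm of the canonical section is dilation invariant. On $X^\circ$ and $B_0$, choose invariant Hermitian metrics as follows. On an end that $D_v$ reaches, the metric is the one just chosen. On an end that $D_v$ does not reach, the canonical section has norm one. Let $F_v$ be the Chern forms. On the ends they are pulled back from $\Sigma$, and those of the $m$ divisors of $C$ span $H^2(\Sigma;\R)$.

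\subsection{Linear theory}

Fix $\delta\in(0,\frac12)$ such that $2-\delta$ is a Fredholm weight for the Laplacian on 3-forms.

\begin{proposition}\label{prop:linear}
On $X^\circ$ and on $B_0$, the following operators have bounded right inverses for each $l$.
\begin{enumerate}
\item $\Delta:C^{l+2}_2\to C^l_0$ on $G$-invariant functions.
\item $\Delta:C^{l+2}_{1-\delta}\to C^l_{-1-\delta}$ on $T$-invariant functions and on $T$-invariant 1-forms.
\item $\mathcal D:C^{l+1}_{1-\delta}\to C^l_{-\delta}$, $\mathcal D(\beta_1,\beta_2)=d\beta_1+{\star}d\beta_2$, from pairs of $T$-invariant 2-forms to $T$-invariant 3-forms.
\end{enumerate}
\end{proposition}
\begin{proof}
We give the proof for $X^\circ$. For $B_0$ one omits the discussion of $o$.

The operators in 1 and 2 are Fredholm by lemma \ref{lem:cone}. An element of the cokernel is an invariant harmonic section with rate $-6$, respectively $-5+\delta$, at both ends. If it is a 1-form, lemma \ref{lem:cone}.2 shows that it tends to zero at $o$ as well as at infinity. Its norm is subharmonic, so it vanishes.

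If it is a function $u$, it decays faster than $r^{-4}$ at infinity. So its flux through the level sets of $r$ is zero. By lemma \ref{lem:cone}.1 the only possible pole at $o$ is a multiple of $r^{-4}$, and this is excluded by the flux. Thus $u=O(r^{-\epsilon})$ at $o$ for all $\epsilon>0$, and integration by parts gives $u=0$.

The range of $\mathcal D$ contains that of the Fredholm operator $\Delta:C^{l+2}_{2-\delta}\to C^l_{-\delta}$ on 3-forms. It is therefore enough to show that a closed and coclosed $T$-invariant 3-form $\gamma=O(r^{-6+\delta})$ vanishes. A right inverse is then obtained from one for $\Delta$ on its range and a finite dimensional complement.

The form $\gamma$ is also closed and coclosed for the metric $r^{-2}g_X$, which has two asymptotically cylindrical ends. For this metric it decays exponentially at infinity. By lemma \ref{lem:cone}.3, it converges exponentially at $o$ to a form $\sigma+r^{-1}dr\wedge\tau$.

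Let $v$ be a vertex of $P_0$. The closed form $F_v$ vanishes near infinity, so Stokes' theorem gives $\int_\Sigma\sigma\wedge F_v=0$. These $F_v$ span $H^2(\Sigma)$, so $\sigma=0$. The same argument for ${\star}\gamma$ gives $\tau=0$. Hence $\gamma$ is square integrable.

By \cite[Proposition 4.9]{APS}, the square integrable harmonic 3-forms are identified with the image of $H^3_c(X^\circ)\to H^3(X^\circ)$. This map factors through $H^3(\hat X)=0$. So $\gamma=0$.
\end{proof}

\section{A Calabi Yau orbifold of infinite topological type}\label{sec:base}

From now on we assume that the sequences \eqref{eq:a}, \eqref{eq:q} satisfy
\begin{equation}\label{eq:Lambda}
q_n/q_{n-1}\ge\Lambda\qquad\text{for all }n\ge0,
\end{equation}
where $\Lambda\ge7^4$ is large. We write $o_\Lambda(1)$ for quantities that tend to zero as $\Lambda\to\infty$, uniformly in $n$ and in the sequences.

\subsection{The gluing}

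Scale and dilate $\omega_X$ and the metric on $B_0$ so that
\begin{equation}\label{eq:normalization}
\int_XF_{v_{0,0}}\wedge F_{v_{1,-1}}\wedge\omega_X=1,\qquad\int_{B_0}F_0\wedge F_{v_{0,0}}\wedge\omega_{B_0}=c.
\end{equation}
This is possible because both integrals are positive multiples of the areas of compact curves. Put
\[
r_{-1}=1,\qquad r_n^2=|\Gamma_n|q_n,\qquad\varrho_n=\sqrt{r_{n-1}r_n}\qquad(n\ge0).
\]
Then $r_n/r_{n-1}\ge\sqrt\Lambda$. Let $\omega_n$ be the metric on $X_n$ induced by $r_n^2\omega_X$, moved by the dilation that makes \eqref{eq:MA} hold. Its radius function is scaled and moved in the same way. It is asymptotic to $\omega_{C_n}$ for $r\ll r_n$ and to $\omega_{C_{n+1}}$ for $r\gg r_n$. We write $X_{-1}=B_0$ and $\omega_{-1}=\omega_{B_0}$.

Let $U_n\subset B_n$ be the preimage of $\{r<\varrho_n\}\subset C_n$. It is homotopy equivalent to $B_n$. Moreover, $U_{n+1}$ is the union of $U_n$ and the region $\{\varrho_n\le r<\varrho_{n+1}\}$ of $X_n$. We define
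\[
B=\bigcup_nU_n,
\]
and we let $M\to B$ be the union of the restrictions of the $M_n$. By lemma \ref{lem:smooth}, $M$ is a simply connected manifold. The radius functions fit together to a proper function $r$ on $B$.

Near $r=\varrho_n$, both $\omega_{n-1}$ and $\omega_n$ differ from $\omega_{C_n}$ by $\ddb$ of a $G$-invariant function. By lemma \ref{lem:potential}, these functions are $o_\Lambda(1)$ in $C^l_2$. Interpolating between them on $\varrho_n\le r\le2\varrho_n$, we obtain a $G$-invariant K\"ahler form $\tilde\omega$ on $B$. It satisfies \eqref{eq:MA} up to an error $o_\Lambda(1)$ in $C^l_0$. On the larger region
\[
W_n=\left\{r_{n-1}^{3/4}r_n^{1/4}\le r\le r_n^{1/4}r_{n+1}^{3/4}\right\}
\]
we have $\tilde\omega-\omega_n=o_\Lambda(1)$ in $C^l_0$. For $n=-1$ the lower bound on $r$ is omitted.

\begin{proposition}\label{prop:base}
Fix a large $l_0$. For $\Lambda$ large, $B$ carries a $G$-invariant K\"ahler form $\omega=\tilde\omega+\ddb u$ that satisfies \eqref{eq:MA}, with $u=o_\Lambda(1)$ in $C^{l_0}_2$. The three operators of proposition \ref{prop:linear} have bounded right inverses on $(B,\omega)$ for $l\le3$.
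\end{proposition}
\begin{proof}
Let $\mathcal P$ be one of the three operators for the metric $\tilde\omega$. Let $\mathcal P_n$ be the same operator for $\omega_n$, and $\mathcal R_n$ the right inverse given by proposition \ref{prop:linear}. The weights are powers of $r$, so the norm of $\mathcal R_n$ is the same for all $n\ge0$.

Choose a partition of unity $\{\phi_n\}$ whose transitions take place in the annuli $\varrho_n\le r\le2\varrho_n$. Choose functions $\psi_n$ of $\log r$, supported in $W_n$ and equal to $1$ on the support of $\phi_n$, such that $|\nabla^j\psi_n|\le C_jr^{-j}/\log\Lambda$ for $j\ge1$. Put
\[
\mathcal Rf=\sum_n\psi_n\mathcal R_n(\phi_nf).
\]
At most two terms are non-zero at any point, so $\mathcal R$ is bounded uniformly in $\Lambda$. Moreover,
\[
\mathcal P\mathcal Rf-f=\sum_n[\mathcal P,\psi_n]\mathcal R_n(\phi_nf)+\sum_n\psi_n(\mathcal P-\mathcal P_n)\mathcal R_n(\phi_nf).
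\]
Thus $\mathcal P\mathcal R-1$ has norm $o_\Lambda(1)$, and $\mathcal P$ has a uniformly bounded right inverse.

Equation \eqref{eq:MA} for $\tilde\omega+\ddb u$ has the form $\Delta u=f+q(\ddb u)$. Here $f=o_\Lambda(1)$, and $q$ is a pointwise function vanishing to second order. We solve it in $C^{l_0}_2$ by the contraction principle, using the first operator. Elliptic regularity makes $u$ smooth, with weighted bounds on all derivatives. Replacing $\tilde\omega$ by $\omega$ changes the three operators by $o_\Lambda(1)$, so they still have right inverses.
\end{proof}

\subsection{The topological condition}

The forms $F_v$ on consecutive pieces agree, since they are dilation invariant on the cones. They define compactly supported $(1,1)$-forms on $B$, bounded in $C^l_{-2}$ uniformly in $v$. The corresponding Hermitian metrics give an invariant connection $\theta$ on $M\to B$ with curvature
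\[
F=\pm2\pi\sum_vh(v)F_v.
\]
For $r_{n-1}\le r\le r_n$ we have $|F|\le Ca_nr^{-2}$ up to a change of the constant, and similarly for the derivatives. Since $a_n\le7^na_0$ and $r_{n-1}\ge\Lambda^{n/2}\ge7^{2n}$,
\begin{equation}\label{eq:F}
F\in C^l_{-3/2}\qquad\text{for all }l.
\end{equation}

\begin{lemma}\label{lem:exact}
$F\wedge\omega$ is exact on each $U_n$.
\end{lemma}
\begin{proof}
Put $w(v,v')=\int_BF_v\wedge F_{v'}\wedge\omega$. For $v\ne v'$ it vanishes unless $v$ and $v'$ are adjacent. By \eqref{eq:relations},
\begin{equation}\label{eq:balance}
\sum_{v'\ne v}w(v,v')(v'-v)=0.
\end{equation}
Since compact divisors generate $H_4(U_n)$, and using \eqref{eq:relations} again, we have to prove that for all $v$
\begin{equation}\label{eq:flux}
\sum_{v'\ne v}w(v,v')(h(v')-h(v))=0.
\end{equation}
For $v=0$ this follows from $\sum_jh(v_{0,j})=0$ and the invariance of $w$ under the rotation.

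Let $v=v_{n,j}$. The curves joining levels $n$ and $n+1$ lie in the part of $B$ modelled on $X_n$. By \eqref{eq:normalization} and the choice of $r_n$,
\[
w(v,\zeta^{-1}\alpha v)=q_n,\qquad w(v,\alpha v)=c'q_n,\qquad w(v_{0,j},0)=c\,q_{-1},
\]
where $c'$ depends only on $\omega_X$. Write $p_n=w(v,\zeta^{\pm1}v)$. For $n\ge1$ the remaining neighbours of $v$ are $\alpha^{-1}v$ and $\zeta\alpha^{-1}v$, with weights $c'q_{n-1}$ and $q_{n-1}$.

Divide \eqref{eq:balance} by $v$. For $n=0$, its imaginary part gives $c'=c$. For every $n\ge0$, its real part gives $p_n=q_n-q_{n-1}$.

For $n\ge1$, the left-hand side of \eqref{eq:flux} is $h(v)/a_n$ times
\[
\begin{cases}
-3p_na_n+q_n(a_{n+1}-2a_n)+q_{n-1}(a_{n-1}-2a_n)&(m=6),\\
-4p_na_n+q_n(a_{n+1}-3a_n)+q_{n-1}(a_{n-1}-3a_n)&(m=4).
\end{cases}
\]
The same formulae hold for $n=0$, because $a_{-1}=a_0$. In both cases the expression equals
\[
q_n(a_{n+1}-\kappa a_n)+q_{n-1}(a_n+a_{n-1}),
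\]
which is zero by \eqref{eq:a} and \eqref{eq:q}.
\end{proof}

We also need primitives with controlled growth.

\begin{lemma}\label{lem:primitive}
Let $\Lambda$ be large and $p\in\{4,5\}$. Let $\eta\in C^3_{-3/2}$ be a smooth $T$-invariant $p$-form on $B$ that is exact on each $U_n$. Then $\eta=d\rho$ for a smooth $T$-invariant $\rho\in C^3_{-1/2}$.
\end{lemma}
\begin{proof}
Fix a large $R$, independent of $\Lambda$. Let $K_n=\{r_n/R\le r\le Rr_n\}$ for $n\ge0$, and $K_{-1}=\{r\le R\}$. After lifting and rescaling, the $K_n$ with $n\ge0$ are one fixed compact domain in $X^\circ$, with conical collars. All constants below are independent of $n$ and $\Lambda$, and all choices are averaged over $T$.

We construct $\rho$ outwards, starting from any primitive on $K_{-1}$. Suppose that $\rho$ is defined on $\{r\le Rr_n\}$, and let $E_n$ be its weighted norm on the outer collar of $K_n$.

Consider the conical region that runs from this collar to the inner collar of $K_{n+1}$. Let $f$ be a radial retraction of the region into the first collar, equal to the identity near its inner boundary. Let $H$ be the associated homotopy operator, so that $\eta-f^*\eta=dH\eta$. We extend $\rho$ by $f^*\rho+H\eta$. Since $p-\frac32>0$, the weighted norm of this extension at radius $r$ is at most
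\[
C\|\eta\|+CE_n(r_n/r)^{p-3/2}.
\]

Next choose a primitive $\rho'$ of $\eta$ on $K_{n+1}$ with norm at most $C\|\eta\|$. On the inner collar, $\rho-\rho'$ is closed. We claim that its class extends to $K_{n+1}$. If $p=5$, this holds because $H^4(\Sigma)=0$. If $p=4$, let $\rho''$ be a primitive of $\eta$ on $U_{n+2}$. Then $\rho-\rho''$ is exact where it is defined, because $H^3(B_{n+1})=0$. So the class of $\rho-\rho'$ is that of $\rho''-\rho'$, which is closed on all of $K_{n+1}$.

Hence $\rho-\rho'=\beta+d\lambda$ on the collar, with $\beta$ closed on $K_{n+1}$. The norms of $\beta$ in $C^3$ and of $\lambda$ in $C^4$ are controlled by that of $\rho-\rho'$. We extend $\rho$ over $K_{n+1}$ by $\rho'+\beta+d(\phi\lambda)$, where $\phi$ is a cut-off equal to $1$ near the inner boundary. This gives
\[
E_{n+1}\le C\|\eta\|+C\Lambda^{-1}E_n.
\]
For $\Lambda$ large the $E_n$ are bounded, and so is the weighted norm of $\rho$.
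\end{proof}

\section{New closed $\Spin(7)$ forms}\label{sec:closed}

Put $M^8=M$ if $k=2$, and $M^8=M\times S^1$ if $k=1$. In both cases $M^8$ is a Seifert $T^2$-bundle over $B$ with an action of $T^4$ covering that of $T$. Its connection $(\theta_1,\theta_2)$ has curvature $(F_1,F_2)$, where $F_2=0$ if $k=1$.

For $\varepsilon>0$ put $e^7=\varepsilon\theta_1$ and $e^8=\varepsilon\theta_2$. Then \eqref{eq:Phi0} defines a smooth $T^4$-invariant $\Spin(7)$-structure $\Phi_0$ on $M^8$. We regard $T^4$-invariant forms on $M^8$ as $T$-invariant sections of $\Lambda^*(T^*B\oplus\R^2)$, and we use the weighted norms of $B$.

\begin{theorem}\label{thm:closed}
For all small $\varepsilon>0$ there is a smooth $T^4$-invariant torsion-free $\Spin(7)$-structure $\Phi$ on $M^8$ with $\|\Phi-\Phi_0\|_{C^3_{-\delta}}\le C\varepsilon$.
\end{theorem}
\begin{proof}
We first correct $\Phi_0$ to a closed form. Since $F_i$ has type $(1,1)$,
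\[
d\Phi_0=\varepsilon\left(e^8\wedge F_1\wedge\omega-e^7\wedge F_2\wedge\omega\right).
\]
By \eqref{eq:F} and lemmas \ref{lem:exact} and \ref{lem:primitive}, $F_i\wedge\omega=d\rho_i$ with $\rho_i\in C^3_{-1/2}$. The 5-form $F_1\wedge\rho_2-F_2\wedge\rho_1$ is closed and lies in $C^3_{-2}$. Since $H^5(U_n)=0$, lemma \ref{lem:primitive} shows that it equals $d\sigma$ with $\sigma\in C^3_{-1/2}$. Put
\[
\chi_0=\varepsilon\left(e^8\wedge\rho_1-e^7\wedge\rho_2\right)+\varepsilon^2\sigma.
\]
Then $d(\Phi_0+\chi_0)=0$ and $\|\chi_0\|_{C^3_{-\delta}}\le C\varepsilon$.

Next we find closed forms with prescribed self-dual part. Let $f=(f_2,f_3)\in C^3_{-\delta}$ be an invariant section of $\Lambda^4_+$. By proposition \ref{prop:base} there are a 1-form $\lambda$ and 2-forms $\beta_1,\beta_2$ in $C^4_{1-\delta}$, depending linearly and boundedly on $f$, such that
\[
\Delta\lambda=d^*f_2,\qquad d\beta_1+{\star}d\beta_2=f_3.
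\]
The function $d^*\lambda$ is harmonic and tends to zero at infinity, so it vanishes. Hence $d^*(f_2-d\lambda)=0$. The 4-form
\[
\mathcal Sf=d\left(e^{78}\wedge\lambda-e^7\wedge\beta_1-e^8\wedge\beta_2\right)+{\star}(f_2-d\lambda)
\]
is therefore closed on $M^8$. The terms in which $d$ falls on $e^7$ or $e^8$ have norm $O(\varepsilon)\|f\|$ in $C^3_{-\delta}$, by \eqref{eq:F}. By \eqref{eq:plus}, the remaining terms have self-dual part $f$. Thus $\mathcal S$ is bounded uniformly in $\varepsilon$, and $\pi_+\mathcal S=1+O(\varepsilon)$.

For $\chi=\chi_0+\mathcal Sf$, equation \eqref{eq:Q} reads
\[
f=Q\left(\pi_-(\chi_0+\mathcal Sf)\right)-\pi_+\chi_0-(\pi_+\mathcal S-1)f.
\]
Multiplication is continuous on $C^3_{-\delta}$, because $r$ is bounded below. For small $\varepsilon$ the right-hand side is therefore a contraction of a ball of radius $C\varepsilon$. Its fixed point gives a closed $\Spin(7)$ form $\Phi=\Phi_0+\chi$.

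Finally, $\chi_-=\pi_-\chi$ is small and solves $d\chi_-+dQ(\chi_-)=-d\Phi_0$. The symbol of $d$ is injective on $\Lambda^4_-$, so $\chi_-$ is smooth by elliptic regularity.
\end{proof}

\section{Properties of the new $\Spin(7)$ manifolds}\label{sec:properties}

Let $g$ be the metric of $\Phi$, and $g_B$ that of $\omega$. The results of sections \ref{sec:asymptotic} and \ref{sec:topology} hold for both values of $k$.

\subsection{Asymptotic behavior}\label{sec:asymptotic}

Take a ball $U$ of radius a small multiple of $r$ in one of the smooth lifts of $B$. Over $U$ the bundle can be trivialized with a connection form of size $O(r|F|)=O(r^{-1/2})$. Passing to the universal cover of the fibres, we find that on $U\times\R^2$
\begin{equation}\label{eq:local}
g=g_B+g_{\R^2}+O(\varepsilon r^{-\delta})
\end{equation}
in the scale invariant $C^3$ norm. The metric $g_B$ has uniformly bounded geometry at scale $r$ on these lifts. Hence $|\mathrm{Rm}_g|\le Cr^{-2}$.

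We have $|\nabla r|\le C$. Each region $\{t\le r\le2t\}$ has diameter at most $Ct$, and the fibres have bounded diameter. So $r$ is comparable to $1+d(p,\cdot)$. It follows that $g$ is complete and satisfies part 1 of theorem \ref{thm:main}.

Summing over the pieces, we obtain
\begin{equation}\label{eq:volume}
\operatorname{Vol}B(p,R)\asymp N^{-n}R^6\qquad\text{for }r_{n-1}\le R\le r_n.
\end{equation}
Now fix any real $\Lambda'\ge2\Lambda$ and take $a_0\ge100\Lambda'$. For $n\ge1$ choose $d_n\equiv1\bmod30$ within distance $15$ of $(a_n+a_{n-1})/\Lambda'$. Then $0<d_n\le a_n$ and $a_{n+1}\ge4a_n$. Condition \eqref{eq:Lambda} holds, and
\[
q_n/q_{n-1}=\Lambda'\left(1+O(4^{-n})\right).
\]
So $r_n^2\asymp(N\Lambda')^n$, and \eqref{eq:volume} gives $\operatorname{Vol}B(p,R)\asymp R^s$ with
\[
s=6-\frac{2\log N}{\log(N\Lambda')}.
\]
As $\Lambda'$ varies, $s$ takes all values in an interval $(s_0,6)$. If instead $d_n=1$ for all $n$, then $q_n/q_{n-1}\to\infty$ and the volume growth is $R^{6-o(1)}$.

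\begin{proposition}
The tangent cone at infinity of $(M^8,g)$ is not unique, and some tangent cone is not a metric cone.
\end{proposition}
\begin{proof}
Let $(Y,y)$ be a subsequential limit of $(M^8,r_n^{-2}g,p)$. The fibres shrink to points, and the groups $\Gamma_n$ converge to $T$ in the Hausdorff sense. The lifted metrics subconverge smoothly. So $Y\setminus\{y\}$ is covered by countably many open sets of the form $U/T$, where $U$ is an invariant open subset of $X^\circ$ with a smooth invariant K\"ahler metric.

Call a point of $Y$ \emph{special} if it has a tangent cone containing no line. Suppose that $x\in U$ is not fixed by $T$. If $V$ is a generator of the action with $V(x)\ne0$, then $JV(x)$ is a non-zero invariant vector in the slice at $x$. So the image of $x$ is not special. At a fixed point the tangent cone is $\C^3/T$. This contains no line, because $T$ fixes no vector in $\C^3$.

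The space $X^\circ$ has $2m$ fixed points, one for each triangle \eqref{eq:triangles}. Hence $Y$ has countably many special points, and at least $2m$ of them differ from $y$. A metric cone has at most one special point, so $Y$ is not a metric cone.

The distances from $y$ to the other special points form a non-empty countable set of positive numbers. This set is not invariant under all rescalings. All rescalings of $(Y,y)$ are tangent cones at infinity, so they cannot all be isometric as pointed spaces.
\end{proof}

\subsection{Topology and symmetry}\label{sec:topology}

By \eqref{eq:relations}, the forms $F_v$ span a space of dimension $m(n+1)-2$ in $H^2(U_n;\R)$. The kernel of the pullback to $M|_{U_n}$ has dimension at most $k$. The $F_v$ are defined on all of $B$, so $b_2(M)=\infty$.

The group $T^{k+2}$ acts effectively on $M$. Since $b_1(M)=0$, every closed invariant 1-form on $M$ has an invariant primitive. For $k=2$, apply this to the contractions of $\Phi$ with three generators of $T^4$. We obtain a multi-moment map, so $M$ is toric.

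\subsection{Full holonomy}

\begin{proposition}\label{prop:holonomy}
If $k=2$ and $\Lambda$ is large, then $\Hol(M,g)=\Spin(7)$.
\end{proposition}
\begin{proof}
$M$ is complete and simply connected, and it is not flat because $b_2(M)\ne0$. If the holonomy is a proper subgroup, then it lies in $G_2$ or in $\SU(4)$ \cite{Bry,Joy}. In the first case $M$ splits off a line. The curvature is constant along the parallel lines and decays at infinity, so it vanishes. This is a contradiction.

In the second case there is a non-zero parallel 2-form $\varpi$ in $\Lambda^2_7$. Under $\SU(3)$ we have $\Lambda^2_7=\R(\omega+e^{78})\oplus\R^6$. The cone $C$ is not flat, so it is locally irreducible \cite{Gal}. Thus a fixed small ball $U\subset C$ has no parallel vector field, and the same is true for all $C^1$-close metrics on $U$.

Place $U$ at radius $\varrho_n$ and rescale by $\varrho_n^{-2}$. By \eqref{eq:local}, along a subsequence the metrics on $U\times\R^2$ converge to a product. For large $\Lambda$ its first factor is close to the cone metric. The forms $\varpi$ subconverge to a non-zero parallel form, whose component in $\R^6$ must vanish. So the limit is a non-zero multiple of $\omega+e^{78}$.

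The rescaled fibres shrink to points. It follows that for large $n$ the integral of $\varpi$ over a fibre is not zero. Let $V_1,V_2$ generate the action on the fibres, and let $\bar\varpi$ be the average of $\varpi$ under this action. Then $\bar\varpi(V_1,V_2)$ does not vanish identically. But $V_1\lrcorner\bar\varpi$ is closed and invariant, so it is the differential of an invariant function. Hence it vanishes on $V_2$, which is a contradiction.
\end{proof}

This proves theorem \ref{thm:main} for $\Spin(7)$.

\begin{remark}
One can also stop the gluing at level $n\ge1$ and keep the whole end of the last piece. The same proof then gives complete toric manifolds with holonomy $\Spin(7)$, finite topological type, volume growth $R^6$ and $b_2\ge6n+2$. The existence of infinitely many complete toric $\Spin(7)$-manifolds over orbifolds was left conditional in \cite{Cav}.
\end{remark}

\section{The $G_2$ case}\label{sec:G2}

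Let $k=1$, so that $M^8=M\times S^1$. Write $e^8=dt$. We show that the Killing field $\partial_t$ is parallel for $g$ when $\varepsilon$ is small.

On $T^4$-invariant functions, the Laplacian of $g$ differs from that of $B$ by an operator of norm $O(\varepsilon)$ from $C^4_{1-\delta}$ to $C^2_{-1-\delta}$. By proposition \ref{prop:base} it has a right inverse. The 1-form $dt$ is coclosed for the metric of $\Phi_0$, so $d^*dt\in C^2_{-1-\delta}$ for $g$. Hence there is an invariant $u\in C^4_{1-\delta}$ such that $\lambda=dt+du$ is closed and coclosed.

Since $g$ is Ricci-flat, both $|\lambda|^2$ and $|\partial_t|^2$ are subharmonic. Both tend to $1$ at infinity, so both are at most $1$. On the other hand $\lambda(\partial_t)=1$. It follows that $\lambda=\partial_t^\flat$ has constant norm, and by Bochner's formula it is parallel.

Therefore $\varphi=\partial_t\lrcorner\Phi$ descends to a torsion-free $G_2$-structure on $M$, and $M^8$ is locally the Riemannian product of $M$ and a line. The quotient map $M^8\to M$ is a Riemannian submersion with fibres of constant length. So completeness and parts 1, 3 and 4 of theorem \ref{thm:main} pass from $M^8$ to $M$. Part 2 was proved in section \ref{sec:topology}.

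The torus $T^3$ acts effectively on $M$ and preserves $\varphi$. Since $b_1(M)=0$, it has multi-moment maps for both $\varphi$ and ${\star}\varphi$, so $M$ is toric. Finally, $M$ is simply connected and, as in the proof of proposition \ref{prop:holonomy}, it has no parallel 1-form. Its holonomy is therefore $G_2$ \cite{Bry}. This completes the proof of theorem \ref{thm:main}.

\end{document}
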